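\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\adj}{adj}
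\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\title[A polynomial bound for $\lambda$-invariants]{A polynomial bound for the Iwasawa $\lambda$-invariants of elliptic curves via mixing of horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cyclotomic $\lambda$-invariants of an elliptic curve over $\QQ$ are less than $p^C$ at all sufficiently large primes $p$, ordinary or supersingular, where $C$ is an absolute constant. The previous bounds, due to Geng--Zhai and Pa\c{s}ol--\c{T}urca\c{s}, have the form $\exp(p^b)$. The main ingredient is a mixing theorem with a power saving for pairs of discrete horocycles of prime power denominator.
\end{abstract}

\maketitle

\section{Introduction}
The Iwasawa theory of an elliptic curve $E/\QQ$ goes back to Mazur \cite{Ma}. It describes the Selmer groups of $E$ along the cyclotomic $\Zp$-extension $\QQ_\infty$ by two integers $\mu$ and $\lambda$. At an ordinary prime with $E[p]$ irreducible, Greenberg \cite{Gr} conjectured that $\mu=0$. In that case $\lambda$ controls both the Mordell--Weil ranks and the $p$-ranks of the Tate--Shafarevich groups in the tower, and one would like to know how large it can be in terms of $p$. At supersingular primes the same question arises for the signed invariants of Kobayashi \cite{Ko} and Pollack \cite{Po}. An answer requires the non-vanishing modulo $p$ of a sum of modular symbols over the $(p-1)$-st roots of unity in $\Zp$. If this is detected at the denominator $p^n$, then $\lambda<p^{n-1}$.

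Two recent papers give bounds for curves of arbitrary rank. Following Chakravarthy's proof that $\mu\leq1$ for large $p$ \cite{Cha}, Geng and Zhai \cite{GZ} proved that $\mu=0$ and $\lambda<\exp(p^{4/5})$ for all large $p$, with a somewhat better exponent depending on the Sato--Tate measure. Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} obtained $\lambda<\exp(p^b)$ for $b>0.623\ldots$, and for $b>0.407\ldots$ in the CM case. For a general newform of weight two and a general tame character, they bounded the mean of $\mu$ over the Galois orbit by about $0.88$, and by about $0.79$ in the CM case. Both papers estimate a second moment by a sieve. This saves a power of $\log p^n$, so $n$ has to grow like a power of $p$. In this paper we save a power of $p^n$, which allows $n$ to be an absolute constant.

\begin{thm*}[cf.~Theorem \ref{thm_main} and Corollary \ref{cor_elliptic}]
There is an absolute constant $C$ with the following property. Let $E/\QQ$ be an elliptic curve and let $p$ be sufficiently large in terms of $E$. Then
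\[
\lambda(E,p)<p^C\quad\text{if $p$ is ordinary},\qquad \lambda^\pm(E,p)<p^C\quad\text{if $p$ is supersingular}.
\]
This holds for the analytic and for the algebraic invariants.
\end{thm*}

The constant $C$ is effective, and we have not tried to optimize it. For general newforms of weight two we lower the bound for the mean of $\mu$ to $3/4+\varepsilon$, again with polynomial control of $\lambda$. We prove nothing at small primes, and for a general newform the vanishing of $\mu$ at each individual place remains open.

The passage from moments of modular symbols to Iwasawa invariants follows \cite{GZ} and \cite{PT}. The new input is Theorem \ref{thm_mixing}. For $q=p^n$, it bounds the correlation between the values of a newform at the points $(a+i)/q$ and $(\eta a+i)/q$ by $O(pq^\varepsilon s^{-\delta})$, where $s$ is the minimum of the lattice $X\equiv\eta Y\pmod q$. For prime denominators, Blomer and Michel \cite{BM} studied such correlations and obtained a logarithmic saving.

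Our proof is an elementary quantitative form of Ratner's shearing argument \cite{Ra}. Ratner's theory was brought into Iwasawa theory by Vatsal \cite{Va}. For real unipotent flows on a product of two modular surfaces, polynomial rates are due to Lindenstrauss, Mohammadi and Wang \cite{LMW}, building on an argument of Venkatesh \cite{Ve}. From this work and from B\'enard--He \cite{BH} we take the idea of following covering numbers through several scales. Two features of our situation keep the proof short. The Hecke relations give an almost optimal bound for a Gowers norm, which replaces the projection theorems used there. The divisor bound replaces the closing lemma.

\section{Modular symbols and Iwasawa invariants}\label{sec_symbols}
In this section we recall the facts on $p$-adic $L$-functions that we need, in the form given in \cite[\S3]{PT}. Put $e(z)=\exp(2\pi iz)$, and let $d(j)$ be the divisor function. Let $f=\sum a_je(jz)$ be a newform of weight two, level $N$ and character $\psi$, with coefficient field $K$. Its Eichler integral is
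\[
I_f(z)=2\pi i\int_{i\infty}^zf(w)\,dw=\sum_{j\geq1}b_je(jz),\qquad b_j=a_j/j,\qquad |b_j|\leq d(j)j^{-1/2}.
\]
The integral also converges for $z\in\QQ$. There are periods $\Omega^\pm$ such that $(I_f(r)\pm I_f(-r))/2\Omega^\pm\in\Ocal_K$ for all $r\in\QQ$. We fix them, and choose the periods of the conjugate forms so that they give the conjugate symbols.

Let $p\nmid 2N$ be a prime unramified in $K$, and let $q=p^n$ with $n\geq2$. For a unit $x$ modulo $q$ put $x^\#=-(Nx)^{-1}$. The Fricke involution gives, for every $y>0$,
\begin{equation}\label{eq_fricke}
I_f\Big(\frac xq\Big)=I_f\Big(\frac xq+iy\Big)-w\,I_{\bar f}\Big(\frac{x^\#}q+\frac{i}{Nq^2y}\Big).
\end{equation}
Here $\bar f=\sum\bar a_je(jz)$, and $w$ has absolute value one and depends only on $f$ and $q$ \cite[(4)]{PT}.

Let $\Delta\subseteq\Zp^\times$ be the group of $(p-1)$-st roots of unity, and let $\chi$ be a complex character of $\Delta$. Let $K_\chi$ be the field generated over $K$ by the values of $\chi$, and let $\Omega$ be the period of sign $\chi(-1)$. For units $x\equiv x'\pmod{q/p}$ we define
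\[
S(x)=\sum_{\eta\in\Delta}\chi(\eta)I_f(\eta x/q),\qquad D(x,x')=\frac{S(x)-S(x')}{\Omega}\in\Ocal_{K_\chi}.
\]
For a prime $\pf\mid p$ of $K_\chi$, let $d_\pf(n)$ be the minimum of $\ord_\pf D(x,x')$ over all such pairs. Note that $\ord_\pf p=1$. By \cite[\S3.2]{PT}, for $p$ large in terms of $f$ we have
\begin{equation}\label{eq_conj}
d_\pf(n)=d_{\bar\pf}(n).
\end{equation}

Put $\omega_j=(1+X)^{p^j}-1$, and consider the Mazur--Tate element
\[
\Theta_n=\Omega^{-1}\sum_{0\leq j<p^{n-1}}S\big((1+p)^j\big)(1+X)^j.
\]
If $\ord_\pf a_p=0$, we call $\pf$ \emph{ordinary} and let $L_\pf\in\Ocal_{K_\chi,\pf}[[X]]$ be the $\chi$-branch of the $p$-adic $L$-function of \cite{MTT}. If $a_p=0$, there are two signed series \cite{Po}, one for each parity of $n$, and we let $L_\pf$ be the one belonging to $n$. In both cases the defining congruences give
\begin{equation}\label{eq_MT}
\omega_{n-2}\Theta_n\in(L_\pf,\omega_{n-1}),
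\end{equation}
see \cite[\S\S3.3--3.4]{PT}. As usual, $\mu(L)$ is the least valuation of a coefficient of $L$, and $\lambda(L)$ is the first index at which it is attained.

\begin{lem}[{cf.~\cite[Lemma 6]{PT}, \cite[\S2]{GZ}}]\label{lem_criterion}
If $d_\pf(n)$ is finite, then $L_\pf\neq0$ and
\[
\mu(L_\pf)+\mathbf 1_{\lambda(L_\pf)\geq p^{n-1}}\leq d_\pf(n).
\]
\end{lem}
\begin{proof}
The coefficients of $\omega_{n-2}\Theta_n$ modulo $\omega_{n-1}$ generate the same ideal as the $D(x,x')$. The series $L_\pf$ is divisible by $p^\mu$. If $\lambda\geq p^{n-1}$, it is divisible by $p^{\mu+1}$ modulo $\omega_{n-1}$, because $\omega_{n-1}\equiv X^{p^{n-1}}\pmod p$. Now apply \eqref{eq_MT}.
\end{proof}

\section{Hecke eigenfunctions on the $p$-adic projective line}
In this section and the next two, $p$ is any prime not dividing $2N$. Vectors are rows, $\|\cdot\|$ is the largest absolute value of an entry, and Haar measures have total mass one.

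For $g=\mat abcd\in\GL_2^+(\RR)$ put
\[
\varphi(g)=c_f\det(g)(ci+d)^{-2}f(gi),
\]
where $c_f>0$ is chosen so that $|\varphi|\leq1$. This function is invariant under scalars and left invariant under $\Gamma_1(N)$. Since $f$ is cuspidal, the Lie derivatives of $\varphi$ are bounded. Hence
\begin{equation}\label{eq_lipschitz}
|\varphi(gg')-\varphi(g)|\ll_f\|g'-1\|\qquad(g'\in\SL_2(\RR)).
\end{equation}

Let $\Sigma$ be the monoid of integral matrices $h\equiv\mat1*0*\pmod N$ whose determinant is a power of $p$. Every lattice $\Lambda\subseteq\ZZ^2$ of $p$-power index is spanned by the rows of some $h_\Lambda\in\Sigma$, which is unique up to left multiplication by $\Gamma_1(N)$. For fixed $g$, the function $\Phi(\Lambda)=\varphi(h_\Lambda g)$ satisfies the Hecke relations
\begin{equation}\label{eq_hecke}
\sum_{[\Lambda:\Lambda']=p}\Phi(\Lambda')=a_p\Phi(\Lambda),\qquad\Phi(p\Lambda)=\psi(p)\Phi(\Lambda).
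\end{equation}
The lattices with cyclic quotient of order $p^l$ are the $\ZZ v+p^l\ZZ^2$ with $v\in\PP^1(\ZZ/p^l)$.

\begin{defin}
For $l\geq1$ we put $F_{g,l}(v)=\Phi(\ZZ v+p^l\ZZ^2)$. We regard $F_{g,l}$ as a function on $\PP^1(\Zp)$.
\end{defin}

\begin{lem}\label{lem_decay}
For $1\leq j\leq l$, the mean of $F_{g,l}$ over a residue class modulo $p^j$ has absolute value at most $(2(l-j)+1)p^{-(l-j)/2}$.
\end{lem}
\begin{proof}
Let $v$ represent the class, and let $A_t$ be the mean of $F_{g,j+t}$ over it. Put $A_{-1}=\Phi(\ZZ v+p^{j-1}\ZZ^2)$. By \eqref{eq_hecke} we have $pA_{t+1}=a_pA_t-\psi(p)A_{t-1}$ for $t\geq0$. Both characteristic roots of this recursion have absolute value $p^{-1/2}$, and $|A_{-1}|,|A_0|\leq1$. Hence $|A_t|\leq(2t+1)p^{-t/2}$.
\end{proof}

For a locally constant function $G$ on $\Zp$, the fourth power of its Gowers norm is
\[
U(G)=\int_{\Zp^3}G(x_1)\overline{G(x_2)G(x_3)}\,G(x_2+x_3-x_1)\,dx=\sum_\xi|\widehat G(\xi)|^4.
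\]
Given $c\in\PP^1(\ZZ/p^l)$, choose $\kappa\in\GL_2(\Zp)$ whose second row represents $c$, and put
\[
U_{g,l}(c)=U\big(x\mapsto F_{g,l}((1,x)\kappa)\big).
\]
Another choice of $\kappa$ amounts to an affine substitution in $x$, which does not change $U$.

\begin{prop}\label{prop_gowers}
The mean of $U_{g,l}(c)$ over $c\in\PP^1(\ZZ/p^l)$ is $O(lp^{1-l})$, with an absolute implied constant.
\end{prop}
\begin{proof}
The mean is an integral over $\kappa\in\GL_2(\Zp)$. We may replace $\kappa$ by $\mat10t1\kappa$ and first average over $t\in p\Zp$. So fix $\kappa$, and put $G(x)=F_{g,l}((1,x)\kappa)$ and $\sigma_t(x)=x/(1+tx)$. We have to bound the mean of $U(G\circ\sigma_t)$.

The map $\sigma_t$ is an isometry of $\Zp$ with inverse $\sigma_{-t}$. Therefore
\[
U(G\circ\sigma_t)=\int_{\Zp^3}G(x_1)\overline{G(x_2)G(x_3)}\,G(x_4)\,dx_1dx_2dx_3,
\]
where $x_4$ is defined by $\sigma_{-t}(x_1)+\sigma_{-t}(x_4)=\sigma_{-t}(x_2)+\sigma_{-t}(x_3)$. Put $y_i=x_i-x_1$ and $u=t/(1-tx_1)$. The defining equation becomes
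\[
\frac{y_4}{1-uy_4}=\frac{y_2}{1-uy_2}+\frac{y_3}{1-uy_3},
\]
and its solution is
\[
y_4=y_2+y_3+y_2y_3\cdot\frac{-2u+u^2(y_2+y_3)}{1-u^2y_2y_3}.
\]
As $p$ is odd, the last fraction, viewed as a function of $t$, is an isometry of $p\Zp$. Thus for fixed $x_1,x_2,x_3$, the point $x_4$ is uniformly distributed in $x_2+x_3-x_1+py_2y_3\Zp$.

For $j\geq1$ consider the region $\ord_p(py_2y_3)=j$ in $\Zp^3$. It has measure at most $jp^{1-j}$ and is a union of residue classes modulo $p^j$. On each of these classes, the four points $x_i$ are independent and uniformly distributed in classes modulo $p^j$. By Lemma \ref{lem_decay}, the mean of $U(G\circ\sigma_t)$ is at most
\[
\sum_{j\leq l}jp^{1-j}\big(2(l-j)+1\big)^4p^{-2(l-j)}+\sum_{j>l}jp^{1-j}\ll lp^{1-l}.\qedhere
\]
\end{proof}

\section{The relative position of two lattices}
Let $q=p^n$ and $\eta\in\Zp^\times$. We put
\[
s(\eta)=\min\{\|(X,Y)\|:\ (X,Y)\in\ZZ^2\smallsetminus\{0\},\ X\equiv\eta Y\bmod q\}.
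\]
By Minkowski's theorem, $s(\eta)\leq q^{1/2}$. In this section we attach $p$-adic matrices to a pair of fractions $a/q$, $\eta a/q$, and show that they take many values when $s(\eta)$ is large.

\subsection{Basic properties}
For $m\leq n$ let $\Lambda_m(a)$ be the row lattice of $g_m(a)=\mat1a0{p^m}\in\Sigma$. It consists of the $(u_1,u_2)$ with $u_2\equiv au_1\pmod{p^m}$. For each $a$ modulo $p^m$ we fix a matrix $B_m(a)\in\Sigma$ of minimal norm with this row lattice. Let
\[
c_m(a)=(0,p^m)B_m(a)^{-1}=(0,1)\adj B_m(a).
\]
This is a primitive integral vector. Up to order and sign, its entries are those of the first column of $B_m(a)$. We abbreviate
\[
B_m^1=B_m(a),\quad B_m^2=B_m(\eta a),\quad c^1_m=c_m(a),\quad c_m^2=c_m(\eta a).
\]

\begin{defin}
The \emph{relative position} at level $m$ is
\[
r_m=r_m(a)=B_m^1\diag(1,\eta)(B_m^2)^{-1}.
\]
\end{defin}
The matrix $\diag(1,\eta)$ maps $\Lambda_m(a)\otimes\Zp$ onto $\Lambda_m(\eta a)\otimes\Zp$. Hence
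\begin{equation}\label{eq_r}
r_m\in\GL_2(\Zp),\qquad\det r_m=\eta,\qquad c_m^1r_m=\eta c_m^2.
\end{equation}
For $m'=m-t$ with $t\geq1$, the \emph{transition matrices} $h_i=B^i_m(B^i_{m'})^{-1}$ are integral, with elementary divisors $1$ and $p^t$. They satisfy
\begin{equation}\label{eq_transition}
r_m=h_1r_{m'}h_2^{-1}.
\end{equation}
The left kernel of $h_i$ modulo $p^t$ is generated by $c^i_m$. The row lattice of $h_1$ corresponds to a point $v\in\PP^1(\ZZ/p^t)$, which we call the \emph{direction} of $a$ from $m'$ to $m$. By \eqref{eq_transition}, the row lattice of $h_2$ corresponds to $vr_{m'}$. Within a fixed class modulo $p^{m'}$, different classes modulo $p^m$ have different directions.

Fix $T>0$ and put $\tau=\diag(T,1)$. Let $M_m(a)$ be the mean of
\[
\varphi(g_n(\tilde a)\tau)\,\overline{\varphi(g_n(\eta\tilde a)\tau)}
\]
over the residues $\tilde a$ modulo $q$ with $\tilde a\equiv a\pmod{p^m}$.

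\begin{lem}\label{lem_M}
Let $l=n-m\geq1$, and let $\kappa\in\GL_2(\Zp)$ be any matrix whose second row represents $c^1_m$ in $\PP^1(\ZZ/p^l)$. Then
\[
M_m(a)=\int_{\Zp}F_{B^1_m\tau,l}\big((1,x)\kappa\big)\,\overline{F_{B^2_m\tau,l}\big((1,x)\kappa r_m\big)}\,dx.
\]
\end{lem}
\begin{proof}
The integral does not depend on $\kappa$, so we may take $\kappa=g_m(a)(B_m^1)^{-1}$. For $\tilde a=a+p^mx$ we have $g_n(\tilde a)=\mat1x0{p^l}\kappa B^1_m$. In the basis $B^1_m$, the lattice $\Lambda_n(\tilde a)$ therefore corresponds to the point $(1,x)\kappa$. Applying $\diag(1,\eta)$ shows that in the basis $B^2_m$, the lattice $\Lambda_n(\eta\tilde a)$ corresponds to $(1,x)\kappa r_m$.
\end{proof}

\subsection{Counting estimates}

\begin{lem}\label{lem_count}
Let $Z\geq1$ and $l\geq1$, and let $a$ be uniformly distributed modulo $p^m$.
\begin{enumerate}
\item The probability that $\|B_m(a)\|>Zp^{m/2}$ is $O_N(Z^{-2})$.
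\item Let $2l\leq m$. The probability that $\|B_m(a)\|\leq Zp^{m/2}$ and that $c_m(a)$ represents a given point of $\PP^1(\ZZ/p^l)$ is $O(Z^4p^{-l})$.
\item Let $m=n-l$ and $p^l\leq s(\eta)$. The probability that $\|B^1_m\|,\|B_m^2\|\leq Zp^{m/2}$ and that $r_m$ lies in a given class modulo $p^l$ is $O_\varepsilon(Z^5q^\varepsilon p^{-l})$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A reduced basis is moved into $\Sigma$ by one of finitely many matrices depending only on $N$. So if $\|B_m(a)\|>Zp^{m/2}$, then $\Lambda_m(a)$ contains a non-zero vector $(u_1,u_2)$ of norm at most $R\ll_Np^{m/2}/Z$. We may assume $R<p^m$, so that $u_1\neq0$. If $\ord_pu_1=j$, then $p^j\mid u_2$. There are $O(R^2p^{-2j})$ such vectors, and each belongs to $p^j$ classes $a$. This gives $O(R^2)$ classes in all.

(b) The first column of $B_m(a)$ lies in a given lattice of index $p^l$, so it has $O(Z^2p^{m-l})$ possible values. Its norm is at least $p^{m/2}/2Z$, because the determinant is $p^m$. It determines the second column up to adding an integral multiple of itself. This leaves $O(Z^2)$ choices.

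(c) We may discard the class $a=0$, since $l\leq n/2\leq m$. Choose rows $(u_1,u_2)$ of $B^1_m$ and $(u_1',u_2')$ of $B_m^2$ with $p\nmid u_1u_1'$. Then $u_2u_2'\neq0$. Put $X=u_1u_2'$ and $Y=u_2u_1'$. One of the entries of $r_m$ is $\pm(X-\eta Y)/p^m$. Hence $(X,Y)$ lies in one of at most eight given cosets of the lattice $X\equiv\eta Y\pmod q$. It has norm at most $H=Z^2p^m$, so the number of possibilities is
\[
\ll1+H/s(\eta)+H^2/q\ll Z^4p^{m-l}.
\]
By the divisor bound, $(X,Y)$ leaves $O_\varepsilon(Zq^\varepsilon)$ choices for $(u_1,u_2)$. This vector determines $a$ modulo $p^m$.
\end{proof}

\section{Mixing of horocycles of prime power denominator}
For $T>0$ and $y=T/q$ we consider the correlation
\[
\Ccal(\eta,T)=\frac1q\sum_{a\bmod q}y^2f\Big(\frac aq+iy\Big)\overline{f\Big(\frac{\eta a}q+iy\Big)}.
\]
Since $\varphi(g_n(a)\tau)=c_f\,yf(a/q+iy)$, we have $M_0=c_f^2\,\Ccal(\eta,T)$.

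\begin{thm}\label{thm_mixing}
There is an absolute constant $\delta>0$ such that
\[
\Ccal(\eta,T)\ll_{f,\varepsilon}p\,(T+T^{-1})\,q^\varepsilon s(\eta)^{-\delta}
\]
for all primes $p\nmid2N$, all $q=p^n$ with $n\geq1$, all $\eta\in\Zp^\times$ and all $T>0$.
\end{thm}

We will show that a large correlation forces the relative position to take few values on a large set of residues, and then compare this with Lemma \ref{lem_count}(c). Let $k$ be the largest integer with $p^{32k}\leq s(\eta)$. We will have $\delta\leq1/32$, so the theorem is trivial if $k=0$. Assume that $k\geq1$ and $\vartheta:=|M_0|>0$. Note that $n\geq64k$. Put
\[
Z=c\,pn(T+T^{-1})\vartheta^{-1},
\]
where $c$ is a large constant depending only on $f$. We write $A\preccurlyeq B$ if $A\leq Z^{O(1)}B$ with an absolute exponent. We will use the levels $n-l$ for the six \emph{depths}
\[
l\in\{9k,\,12k,\,16k,\,18k,\,24k,\,32k\}.
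\]

Choose a set $\Ncal\subseteq\SL_2(\RR)$ with $|\Ncal|\preccurlyeq1$ such that each $g\in\SL_2(\RR)$ with $\|g\|\leq Z$ has a \emph{rounding} $\tilde g\in\Ncal$ with $\|\tilde g^{-1}g-1\|\leq Z^{-2}$. By \eqref{eq_lipschitz}, for all $l$ we have
\begin{equation}\label{eq_round}
\sup|F_{g\tau,l}-F_{\tilde g\tau,l}|\leq\vartheta/8.
\end{equation}

\begin{lem}\label{lem_good}
Put $\rho=\vartheta/48$. There is a set $\Acal\subseteq\ZZ/q$ of density at least $\vartheta/8$ such that the following hold for all $a\in\Acal$, every depth $l$, $m=n-l$ and $i=1,2$:
\begin{enumerate}
\item $|M_m(a)|\geq\vartheta/2$.
\item $\|B^i_m\|\leq Zp^{m/2}$.
\item If $l\leq16k$, then $U_{\tilde g\tau,l}(c^i_m)\preccurlyeq p^{-l}$ for all $\tilde g\in\Ncal$.
\item $\Acal$ has relative density at least $\rho$ in the class of $a$ modulo $p^m$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\zeta$ of absolute value one with $\zeta M_0=\vartheta$. Consider the $a$ for which $\operatorname{Re}\zeta M_m(a)<\vartheta/2$ for some $m$. Taking the least such $m$, we write this set as a disjoint union of residue classes, on each of which $\operatorname{Re}\zeta M_n$ has mean less than $\vartheta/2$. The overall mean is $\vartheta$ and $|M_n|\leq1$. So (a) holds on a set of density at least $\vartheta/2$.

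Both $a$ and $\eta a$ are uniformly distributed. By Lemma \ref{lem_count}(a), condition (b) fails on a set of density at most $\vartheta/8$. By Proposition \ref{prop_gowers}, the number of points of $\PP^1(\ZZ/p^l)$ at which $U_{\tilde g\tau,l}>Z^Ap^{-l}$ for some $\tilde g\in\Ncal$ is $\preccurlyeq Z^{-A}p^l$, uniformly in $A$. Take a sufficiently large absolute constant $A$. By Lemma \ref{lem_count}(b), imposing (c) removes a further set of density at most $\vartheta/8$.

A set of density at least $\vartheta/4$ remains. As long as it meets a class at one of the six levels in relative density less than $\rho$, delete that class. No class is deleted twice, so the total loss of density is at most $6\rho=\vartheta/8$.
\end{proof}

For $a\in\Acal$, a transition matrix of determinant $p^t$ between two of our levels has norm $\preccurlyeq p^{t/2}$, by (b). Two such matrices with the same row lattice differ on the left by an element of $\SL_2(\ZZ)$ of norm $\preccurlyeq1$. The same holds on the right for the column lattice, which is determined by the left kernel modulo $p^t$. We conclude:
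\begin{itemize}
\item[$(*)$] Given its row lattice, or given its left kernel modulo $p^t$, a transition matrix has $\preccurlyeq1$ possible values on $\Acal$.
\end{itemize}

Let $R(l,j)$ be the number of values of $r_{n-l}(a)$ modulo $p^j$ for $a\in\Acal$. The first of the next two lemmas passes to a greater depth at the cost of some precision. The second, which is the shearing step, restores the precision.

\begin{lem}\label{lem_back}
If $l$ and $l+t$ are depths and $1\leq t<l$, then $R(l+t,l-t)\preccurlyeq R(l,l)$.
\end{lem}
\begin{proof}
Put $m=n-l$ and $m'=m-t$. We count the pairs $(r_{m'}\bmod p^{l-t},\,v)$ arising from $a\in\Acal$, where $v$ is the direction from $m'$ to $m$. By (d), there are at least $\rho p^tR(l+t,l-t)$ of them.

On the other hand, there are at most $2p^tR(l,l)$ choices for $v$ and $r_m$ modulo $p^l$. Fix one. By $(*)$ there are $\preccurlyeq1$ choices for $h_1$. This matrix determines $c_m^1$ in $\PP^1(\ZZ/p^t)$, and hence $c_m^2$ by \eqref{eq_r}. By $(*)$ again, there are $\preccurlyeq1$ choices for $h_2$. Now $r_{m'}=p^{-t}\adj(h_1)r_mh_2$ is determined modulo $p^{l-t}$.
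\end{proof}

\begin{lem}\label{lem_shear}
For $l\in\{9k,12k,16k\}$ we have $R(2l,2l)\preccurlyeq R(2l,l)$.
\end{lem}
\begin{proof}
Put $m=n-l$ and $m'=n-2l$. Fix $r\in\GL_2(\Zp)$ of determinant $\eta$, and consider only the $a\in\Acal$ with $r_{m'}(a)\equiv r\pmod{p^l}$. Write
\[
r_{m'}(a)=(1+p^lW(a))\,r.
\]
We regard $W(a)$ as a matrix modulo $p^l$. Its trace is zero, because $\det r_{m'}=\eta$. We have to show that it takes $\preccurlyeq1$ values. For $v=(v_1,v_2)$ let $v^\perp$ be the column with entries $v_2,-v_1$. To $W=\mat\alpha\beta\gamma{-\alpha}$ we attach the quadratic form
\[
Q_W(v)=vWv^\perp=-\beta v_1^2+2\alpha v_1v_2+\gamma v_2^2.
\]
Fix a representative for each point of $\PP^1(\ZZ/p^l)$.

\textit{Claim:} Among the $a$ with a given direction $v$ from $m'$ to $m$, the residue $Q_{W(a)}(v)$ takes $\preccurlyeq1$ values.

\textit{Proof of the claim:} The row lattices of $h_1$ and $h_2$ correspond to $v$ and $vr$. By $(*)$, at the cost of a factor $\preccurlyeq1$ we may fix $h_1$ and $h_2$. We may also fix the roundings $\tilde g_i$ of $p^{-m/2}B^i_m$. Let $a_0$ be one residue with these data and let $a$ be any other. By \eqref{eq_transition},
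\[
r_m(a)\equiv(1+Y)\,r_m(a_0)\pmod{p^l},\qquad Y=h_1\big(W(a)-W(a_0)\big)\adj h_1.
\]
Choose $\kappa\in\GL_2(\Zp)$ whose second row $c$ generates the left kernel of $h_1$ modulo $p^l$. Then $c$ represents $c^1_m$ for both $a$ and $a_0$. Modulo $p^l$ we have $cY=0$ and $Yh_1=0$, and the second equation says that the rows of $Y$ are multiples of $c$. Therefore $\kappa Y\kappa^{-1}=\mat0z00$ for some $z\in\ZZ/p^l$. Put
\[
G_1(x)=F_{\tilde g_1\tau,l}\big((1,x)\kappa\big),\qquad G_2(x)=F_{\tilde g_2\tau,l}\big((1,x)\kappa r_m(a_0)\big),
\]
and $J(z)=\int_{\Zp}G_1(x)\overline{G_2(x+z)}\,dx$. These functions do not depend on $a$. Lemma \ref{lem_M} and \eqref{eq_round} give $|M_m(a)-J(z)|\leq\vartheta/4$. So $|J(z)|\geq\vartheta/4$ by (a).

By \eqref{eq_r}, the second row of $\kappa r_m(a_0)$ represents $c^2_m$ for $a_0$. Thus Parseval's identity, the Cauchy--Schwarz inequality and (c) give
\[
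\sum_{z\bmod p^l}|J(z)|^2=p^l\sum_\xi|\widehat G_1(\xi)\widehat G_2(\xi)|^2\leq p^l\,U(G_1)^{1/2}U(G_2)^{1/2}\preccurlyeq1.
\]
Hence $z$, and with it $Y$, takes $\preccurlyeq1$ values. Modulo $p^l$, the vector $v$ is a combination of the rows of $h_1$, and $v^\perp$ is a combination of the columns of $\adj h_1$. So $Y$ determines $Q_{W(a)}(v)-Q_{W(a_0)}(v)$. This proves the claim.

Let $j$ be the least integer with $p^j\geq4/\rho$, so that $p^j\preccurlyeq1$. If $j>l$, the lemma is trivial. Otherwise we count the quadruples $(W,v,v',v'')$ in which $v,v',v''$ are pairwise distinct in $\PP^1(\ZZ/p^j)$ and each of them is the direction of some $a$ with $W(a)=W$.

By (d), each value of $W$ occurs with at least $\rho p^l$ directions. A class modulo $p^j$ contains at most $\rho p^l/4$ directions. So each value of $W$ occurs in at least $(\rho p^l/2)^3$ quadruples.

Conversely, there are at most $(2p^l)^3$ triples $(v,v',v'')$. For each of them, the claim leaves $\preccurlyeq1$ values for $(Q_W(v),Q_W(v'),Q_W(v''))$. The linear map from $(\alpha,\beta,\gamma)$ to this vector has determinant
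\[
\pm2\det(v,v')\det(v,v'')\det(v',v''),
\]
of valuation less than $3j$. Its fibres modulo $p^l$ therefore have at most $p^{3j}\preccurlyeq1$ elements. So there are $\preccurlyeq p^{3l}$ quadruples, and $W$ takes $\preccurlyeq1$ values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mixing}]
We apply Lemmas \ref{lem_shear} and \ref{lem_back} in turn:
\begin{align*}
R(32k,32k)&\preccurlyeq R(32k,16k)\preccurlyeq R(24k,24k)\preccurlyeq R(24k,12k)\\
&\preccurlyeq R(18k,18k)\preccurlyeq R(18k,9k)\leq p^{27k}.
\end{align*}
The last inequality counts all matrices of determinant $\eta$ modulo $p^{9k}$. By Lemma \ref{lem_count}(c) with $l=32k$, the density of $\Acal$ satisfies
\[
\vartheta/8\ll_\varepsilon Z^5q^\varepsilon p^{-32k}R(32k,32k).
\]
Hence $p^{5k}\ll_\varepsilon Z^{O(1)}q^\varepsilon$. Since $s(\eta)<p^{32(k+1)}$ and $Z\geq p$, we get $Z\gg_\varepsilon q^{-\varepsilon}s(\eta)^\delta$ for an absolute constant $0<\delta\leq1/32$. The theorem follows from the definition of $Z$, because $n\ll_\varepsilon q^\varepsilon$.
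\end{proof}

\section{The Teichm\"uller subgroup}
From now on we fix integers $\nu\geq4$ and $n\geq32\nu/\delta$, and let $p$ tend to infinity. Implied constants and terms $o(1)$ may depend on $f$, $\nu$ and $n$, but not on $\chi$. In particular $d(j)=p^{o(1)}$ for $j\leq q^{O(1)}$. Put $V=q^{1/(8\nu)}$, so that
\begin{equation}\label{eq_V}
V^{1/2}\geq V^\delta\geq p^4.
\end{equation}
We need one multiplicative and one additive property of $\Delta$. The first rests on the product set estimate of Bourgain, Konyagin and Shparlinski \cite{BKS}. We include a proof.

\begin{lem}\label{lem_small}
Let $\Scal$ be the set of reduced fractions $u/v$ with $1\leq u,v\leq V$ and $p\nmid uv$ which are congruent to an element of $\Delta$ modulo $p^{\lceil n/2\rceil}$. Then $|\Scal|\leq p^{1/\nu+o(1)}$. In particular, at most $p^{1/\nu+o(1)}$ elements $\eta\in\Delta$ satisfy $s(\eta)\leq V$.
\end{lem}
\begin{proof}
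Fix $\theta>0$. Choose positive integers $u_0,v_0$ maximizing
\[
(u_0v_0)^\theta\cdot\#\{u/v\in\Scal:\ u_0\mid u,\ v_0\mid v\},
\]
and let $\Scal'$ be the corresponding set of fractions $(u/u_0)/(v/v_0)$. By maximality, $|\Scal'|\geq V^{-2\theta}|\Scal|$, and any integer $t\geq1$ divides at most a proportion $t^{-\theta}$ of the numerators in $\Scal'$. For a given $v\leq V$, the proportion of numerators $u$ with $\gcd(u,v)>p^\theta$ is therefore at most $d(v)p^{-\theta^2}=o(1)$.

So at least half of the $\nu$-tuples $(u_i/v_i)$ in $\Scal'$ satisfy $\gcd(\prod u_i,\prod v_i)\leq p^{\nu^2\theta}$. A given rational number is the product of at most $p^{\nu^2\theta+o(1)}$ such tuples. All the products lie in one coset of $\Delta$ modulo $p^{\lceil n/2\rceil}$, and distinct products are incongruent because $V^{2\nu}=q^{1/4}$. Hence $|\Scal'|^\nu\leq p^{1+\nu^2\theta+o(1)}$. As $\theta$ is arbitrary, the first assertion follows.

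If $s(\eta)\leq V$, take a shortest vector $(X,Y)$. Both entries are non-zero, and they have the same valuation, which is at most $n/(8\nu)$. So $|X/Y|$ belongs to $\Scal$, and it determines $\eta$ up to sign.
\end{proof}

\begin{lem}[Heath-Brown--Konyagin]\label{lem_energy}
The congruence $\eta_1+\eta_2\equiv\eta_3+\eta_4\pmod q$ has $O(p^{5/2})$ solutions in $\Delta$.
\end{lem}
\begin{proof}
It suffices to count modulo $p^2$. Put $H_0(a)=\sum_{\eta\in\Delta}e(a\eta/p^2)$. Then $1+H_0(a)$ is Heilbronn's sum $\sum_{j=1}^pe(aj^p/p^2)$, and \cite[Theorem 2]{HBK} gives $\sum_{r\bmod p}|H_0(a+rp)|^4\ll p^{7/2}$ for $p\nmid a$. The multiples of $p$ contribute $O(p^4)$ to $\sum_{a\bmod p^2}|H_0(a)|^4$. So this sum is $O(p^{9/2})$, and it equals $p^2$ times the number of solutions.
\end{proof}

\section{The Iwasawa invariants and moments of modular symbols}
We return to the notation of Section \ref{sec_symbols}, and write $f_\pf$ for the residue degree of $\pf$.

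\begin{thm}\label{thm_main}
For every $0<\varepsilon<1/4$ there is a constant $C=C(\varepsilon)$ with the following property. Let $f$ be a newform of weight two, let $p$ be sufficiently large in terms of $f$ and $\varepsilon$, and let $\chi$ be any character of $\Delta$.
\begin{enumerate}
\item We have
\[
\frac1{[K_\chi:\QQ]}\sum_{\pf\mid p\ \mathrm{ordinary}}f_\pf\Big(\mu(L_\pf)+\mathbf 1_{\lambda(L_\pf)\geq p^C}\Big)\leq\frac34+\varepsilon.
\]
If $a_p=0$, the same holds for each of the two signed series, with the sum taken over all $\pf\mid p$.
\item If the maximal real subfield of $K_\chi$ has only one prime above $p$, then all the series in (a) satisfy $\mu=0$ and $\lambda<p^C$.
\end{enumerate}
\end{thm}

As in \cite{GZ} and \cite{PT}, we look for a difference $D(x,x')$ which is non-zero and small in all embeddings. This needs an upper bound for the second moment of $S$ and a lower bound for one of its Fourier coefficients. We write $\EE$ for the mean over the units $x$ modulo $q$. The mean of a non-negative function over the units is at most twice its mean over all residues.

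\begin{lem}\label{lem_second}
We have $\EE|S(x)|^2\leq p^{1+1/\nu+o(1)}$.
\end{lem}
\begin{proof}
Apply \eqref{eq_fricke} with $y_0=1/(q\sqrt N)$. The map $x\mapsto x^\#$ permutes the units, and $(\eta x)^\#=\eta^{-1}x^\#$. So the second term has the same shape as the first, with $(\bar f,\bar\chi)$ in place of $(f,\chi)$. It is therefore enough to bound the mean square of $\sum_\eta\chi(\eta)I_f(\eta x/q+iy_0)$ over all $x$ modulo $q$. Put $y_1=p/q$. For real $z$ we have
\begin{equation}\label{eq_split}
I_f(z+iy_0)=I_f(z+iy_1)+2\pi\int_{y_0}^{y_1}yf(z+iy)\,\frac{dy}y.
\end{equation}

Let $y=T/q$ lie in the range of integration, so that $N^{-1/2}\leq T\leq p$. The mean square of $\sum_\eta\chi(\eta)yf(\eta x/q+iy)$ is at most $p\sum_{\eta\in\Delta}|\Ccal(\eta,T)|$. If $s(\eta)\leq V$, we use the trivial bound $\Ccal(\eta,T)\ll1$. Otherwise Theorem \ref{thm_mixing} and \eqref{eq_V} give $|\Ccal(\eta,T)|\leq p^{-2+o(1)}$. By Lemma \ref{lem_small}, the mean square is at most $p^{1+1/\nu+o(1)}$. By Minkowski's inequality, the integral in \eqref{eq_split} costs only a further factor $O(\log^2p)$.

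The first term of \eqref{eq_split} gives a mean square of at most
\[
p\sum_{\eta\in\Delta}\ \sum_{j\equiv\eta j'\bmod q}|b_jb_{j'}|\,e^{-2\pi(j+j')y_1}.
\]
We may restrict to $j,j'\leq(\log q)^2q/p$, and split the inner sum into $O(\log^2q)$ boxes $J\leq j<2J$, $J'\leq j'<2J'$. If a box contains two independent points of the lattice $j\equiv\eta j'\pmod q$, it contains $O(JJ'/q)$ points. These contribute at most $p^{o(1)}(JJ')^{1/2}/q\leq p^{-1+o(1)}$. Otherwise its points are multiples of one lattice vector $(u,v)$, and they contribute at most $p^{o(1)}(uv)^{-1/2}\leq p^{o(1)}s(\eta)^{-1/2}$. Lemma \ref{lem_small} and \eqref{eq_V} again give the bound $p^{1+1/\nu+o(1)}$.
\end{proof}

The next lemma is a first moment computation in the manner of Rohrlich \cite{Ro}. We cannot exclude that small integers lie in $\Delta$ modulo $q$. As in Chinta's work \cite{Chi}, a mollifier removes their contribution.

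\begin{lem}\label{lem_first}
For large $p$ there is a unit $\xi$ modulo $q$ with $|\EE\,S(x)e(-\xi x/q)|\geq p^{-2/\nu}$.
\end{lem}
\begin{proof}
Let $(\beta_m)$ be the Dirichlet inverse of $(b_j)$. The Euler product shows that $|\beta_m|\leq d(m)m^{-1/2}$. Put $P=p^{3/\nu}<p$, and write $\bar m$ for the inverse of $m$ modulo $q$. Since $\sum_{m\leq P}|\beta_m|\leq P^{1/2}p^{o(1)}$, it suffices to prove
\begin{equation}\label{eq_mollified}
\sum_{m\leq P}\beta_m\,\EE\,S(x)e(-\bar mx/q)=1+o(1).
\end{equation}
Apply \eqref{eq_fricke} with $y=q^{-3/2}$. In the second term, the Fourier series is damped by $\exp(-2\pi j/(N\sqrt q))$. The sums over $x$ are Kloosterman sums modulo an odd prime power with one argument a unit, so they are at most $2\sqrt q$ in absolute value. This term therefore contributes at most $p^{2+o(1)}q^{-1/4}=o(1)$.

Put $\mathfrak c(u)=\EE\,e(ux/q)$. The first term contributes
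\[
\sum_{t\geq1}\gamma_t\sum_{\eta\in\Delta}\chi(\eta)\,\mathfrak c(t\eta-1),\qquad\gamma_t=\sum_{jm=t,\ m\leq P}\beta_mb_je^{-2\pi jy}.
\]
We have $\mathfrak c(0)=1$, $|\mathfrak c(u)|\leq1$, and $\mathfrak c(u)=0$ unless $q/p$ divides $u$. Hence the inner sum vanishes unless $t$ lies in $\Delta$ modulo $q/p$, and then it has a single non-zero term.

For $t\leq P$ we have $\gamma_t=\mathbf 1_{t=1}+O(p^2y)$. These $t$ contribute $1+o(1)$. In general $|\gamma_t|\leq d(t)^3t^{-1/2}e^{-2\pi ty/P}$. By Lemma \ref{lem_small}, the range $P<t\leq V$ contributes at most $p^{1/\nu+o(1)}P^{-1/2}=o(1)$. The remaining $t$ lie in $p-1$ progressions modulo $q/p$, and contribute at most
\[
p^{1+o(1)}\Big(V^{-1/2}+\frac pq\,(P/y)^{1/2}\Big)=o(1).
\]
This proves \eqref{eq_mollified}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $\nu\geq6/\varepsilon$, and let $n\geq32\nu/\delta$ be fixed. Let $(x,x')$ be a uniformly chosen pair of units with $x\equiv x'\pmod{q/p}$, and let $\EE$ now denote the mean over such pairs. Let $\pi_0$ be the probability that $D(x,x')\neq0$. With $\xi$ as in Lemma \ref{lem_first}, put
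\[
H(x)=\sum_{\eta\in\Delta}\chi(\eta)e(\xi\eta x/q).
\]
This function has mean zero on each class modulo $q/p$, so $\EE\,S(x')\overline{H(x)}=0$. Since $S(\eta^{-1}x)=\chi(\eta)S(x)$, we get
\[
\big|\EE\,(S(x)-S(x'))\overline{H(x)}\big|=(p-1)\,\big|\EE\,S(x)e(-\xi x/q)\big|\gg p^{1-2/\nu}.
\]
Lemma \ref{lem_energy} gives $\EE|H|^4\ll p^{5/2}$. By H\"older's inequality and Lemma \ref{lem_second},
\[
p^{1-2/\nu}\leq\big(p^{1+1/\nu+o(1)}\big)^{1/2}\,p^{5/8}\,\pi_0^{1/4},
\]
that is, $\pi_0\geq p^{-1/2-10/\nu-o(1)}$.

Now apply Lemma \ref{lem_second} to the conjugate pairs $(f^\iota,\chi^\iota)$, where $\iota$ runs through the complex embeddings of $K_\chi$. Only finitely many forms and periods occur, and the lemma is uniform in the character. So the expectation of $[K_\chi:\QQ]^{-1}\sum_\iota|\iota D|^2$ is at most $p^{1+1/\nu+o(1)}$. Dividing by $\pi_0$, we find a pair with $D\neq0$ and
\[
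|N_{K_\chi/\QQ}D|^{2/[K_\chi:\QQ]}\leq\frac1{[K_\chi:\QQ]}\sum_\iota|\iota D|^2\leq p^{3/2+11/\nu+o(1)}.
\]
As $D$ is an algebraic integer, it follows for large $p$ that
\[
\frac1{[K_\chi:\QQ]}\sum_{\pf\mid p}f_\pf\,d_\pf(n)\leq\frac34+\varepsilon.
\]
Put $C=\lceil32\nu/\delta\rceil$. We use this inequality for $n=C$ and $n=C+1$, which covers both parities. Part (a) follows from Lemma \ref{lem_criterion}. In the situation of (b), all the $d_\pf(n)$ are equal by \eqref{eq_conj}. They are less than one, so they vanish, and Lemma \ref{lem_criterion} gives the assertion.
\end{proof}

\begin{cor}\label{cor_elliptic}
Let $C=C(1/5)$, let $E/\QQ$ be an elliptic curve, and let $p$ be sufficiently large in terms of $E$. If $p$ is ordinary, the $p$-adic $L$-function of $E$ and the dual Selmer group of $E$ over $\QQ_\infty$ have $\mu=0$ and $\lambda<p^C$. If $p$ is supersingular, the same holds for both signed $p$-adic $L$-functions and both signed dual Selmer groups.
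\end{cor}
\begin{proof}
Apply Theorem \ref{thm_main}(b) to the newform of $E$ and $\chi=1$. At a supersingular prime $p\geq5$ we have $a_p=0$. The period $\Omega^+$ is a fixed rational multiple of the real N\'eron period, so the choice of period does not matter for large $p$. This proves the analytic assertions.

For large $p$, the characteristic power series of each of the dual Selmer groups divides the corresponding $p$-adic $L$-function in $\Zp[[X]]$. In the ordinary case this is due to Kato \cite[Theorem 17.4]{Ka} and, for CM curves, to Rubin \cite[Theorem 12.3]{Ru}; see \cite[Remark 2.5]{GZ}. In the supersingular case it is due to Kobayashi \cite[Theorem 1.3]{Ko} and, for CM curves, to Pollack and Rubin \cite{PR}. The algebraic invariants are therefore at most the analytic ones.
\end{proof}

\end{document}
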